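\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb, amsmath, enumerate}
\usepackage[colorlinks]{hyperref}

\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\Qp}{\QQ_p}
\newcommand{\Zp}{\ZZ_p}
\newcommand{\Fp}{\mathbf{F}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\tr}{tr}

\newtheorem{definition}{Definition}[subsection]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
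\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}

\begin{document}

\title{Kato's conjectures imply the Fukaya--Kato conjectures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd prime. We show that the non-commutative Tamagawa number conjecture of Fukaya and Kato is equivalent to Kato's earlier conjecture for commutative coefficient rings, and likewise for the local $\varepsilon$-isomorphism conjecture. Both equivalences come from an unconditional theorem: a multiplicative invariant of representations of $G_{\QQ}$, or of a local Galois group, over commutative $p$-adic rings is always the determinant of a unit of the non-commutative Iwasawa algebra.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Aims}

Let $T$ be a representation of $G_{\QQ}$ over a commutative $p$-adic ring. Kato's generalized Iwasawa main conjecture \cite{kato1} predicts a distinguished trivialization of the determinant of the cohomology of $T$. This ``$\zeta$-isomorphism'' should respect base change and exact sequences, and should be given by the leading term of the $L$-function when $T$ comes from a motive. His local conjecture \cite{kato2} makes a similar prediction for $G_{\Qp}$, with $\varepsilon$-factors in place of $L$-values. Fukaya and Kato \cite{FK} extended both conjectures to non-commutative rings. In that form they contain the $p$-part of the equivariant Tamagawa number conjecture of Burns and Flach \cite{BF}, and they underlie the non-commutative main conjecture of \cite{CFKSV}.

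We prove that, for odd $p$, \emph{the non-commutative conjectures follow from the commutative ones} (Theorems \ref{thm:zeta} and \ref{thm:eps}). In particular, the congruences between $L$-values predicted by \cite{FK} are already consequences of Kato's conjectures.

The reason is the following unconditional statement (Theorem \ref{thm:main}). Let $K$ be $\QQ$ or a finite extension of some $\QQ_\ell$. Suppose that a unit $u(T)\in R^\times$ is given for every representation $T$ of $G_K$ over a finite commutative $\Zp$-algebra $R$, compatibly with base change and multiplicatively in exact sequences. Then there is a single unit $y$ of $\Zp[[G_K]]$ such that
\[ u(T)=\det\nolimits_R(y\mid T)\qquad\text{for all $R$ and $T$.}\]

The usual passage from commutative to non-commutative coefficients, proposed by Burns and Kato, describes $K_1$ of a group ring by congruences between abelian subquotients \cite{katoK1}. These congruences must then be verified by separate arithmetic arguments. This was done for totally real fields by Ritter and Weiss \cite{RW} and by Kakde \cite{kakde}. Kakde \cite{kakdeeps} also treated in this way the $\varepsilon$-factors at $\ell\ne p$, where the commutative case is due to Yasuda \cite{yasuda}. At $\ell=p$, the constructions for crystalline twists \cite{BB,LVZ} and for rank two \cite{nakamura,RJ} start from commutative coefficients. Our theorem requires no information about the values of $u$, and it applies to all coefficient rings, not only to group rings. In exchange it uses all commutative families, including those which are not induced from characters. We do not prove Kato's conjectures themselves, and we do not treat $p=2$.

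\subsection{Outline of the paper}

Section \ref{sect:prelim} introduces invariants, their derivatives, and their integral logarithms in the sense of Oliver and Taylor.

In section \ref{sect:construction} we construct a unit $y$ which gives the right values on Artin representations. Class field theory and Kummer theory reduce this to the affine group $\Zp\rtimes\Zp$, whose $K_1$ was computed by Kato in \cite{katoK1}. For that group the necessary congruences are forced by one explicit family, which we study in appendix \ref{app}.

Section \ref{sect:evaluation} shows that the same unit gives the right value on every family. A family need not lift to characteristic zero, let alone to an Artin representation. We first treat free products and local Galois groups. Neukirch's theorem on embedding problems then handles global families whose splitting field does not contain $\mu_p$, and we remove this restriction using Hilbert's irreducibility theorem and an induction argument. The conjectures are compared in section \ref{sect:conj}.

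\section{Preliminaries}\label{sect:prelim}

\subsection{Notation}

Throughout, $p$ is odd and $\cO$ is the ring of integers of a finite extension $E/\Qp$. For a profinite group $\cG$ we write $\Lambda_\cO(\cG)=\cO[[\cG]]$. An \emph{Artin representation} is a continuous representation over $\overline{E}$ with finite image. A \emph{class function} is always locally constant and $\Zp$-valued. We write $\one_X$ for the characteristic function of a set $X$, and $[n]$ for the map $g\mapsto g^n$. A \emph{local field} is a finite extension of some $\QQ_\ell$, and $G_F(p)$ is the maximal pro-$p$ quotient of $G_F$.

\subsection{Invariants and determinants}

A \emph{family} for $\cG$ is a finitely generated projective module $T$ over a commutative $\cO$-algebra $R$ of finite cardinality, with a continuous $R$-linear action of $\cG$. We assume $R$ to be local whenever this is convenient.

\begin{definition}
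An invariant of $\cG$ over $\cO$ assigns to each isomorphism class of families a unit $u(T)\in R^\times$, compatibly with base change $R\to R'$, in such a way that $u(T)=u(T')u(T'')$ for every exact sequence $0\to T'\to T\to T''\to 0$ of families over $R$.
\end{definition}

By passage to the limit, $u$ is also defined over complete Noetherian semi-local $\cO$-algebras with finite residue fields. A unit $y\in\Lambda_\cO(\cG)^\times$ gives the invariant $\det_y(T)=\det_R(y\mid T)$. From an invariant $u$ we obtain further ones:
\begin{itemize}
\item $j_*u(T)=u(j^*T)$, for a continuous homomorphism $j:\cG\to\cG'$;
\item $u_H(T)=u(\Ind_H^\cG T)$, for an open subgroup $H$;
\item $T\mapsto u(Y\otimes_\cO T)$, for an $\cO$-lattice $Y$ with an action of $\cG$.
\end{itemize}

\begin{lemma}\label{lem:basic}
Let $u$ be an invariant.
\begin{enumerate}[(a)]
\item If $T$ is a family and $Y$ is an $\cO$-lattice on which $\cG$ has finite image, then $u(Y\otimes T)$ depends on $Y$ only through $E\otimes Y$.
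\item All stable lattices in a continuous representation $V$ over $\overline{E}$ have the same invariant, which we denote by $u(V)$.
\item Let $\tau$ be an Artin representation. If $u(\tau\otimes\chi)=1$ for all Artin characters $\chi$ of degree one, then the same holds for all continuous characters $\chi$ with values in any coefficient ring over which $\tau$ is defined.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is Swan's theorem that $G_0(\cO[G])\cong G_0(E[G])$ for finite $G$ \cite[\S39]{CR}. For (b), let $T\subset T'$ be two lattices, and write $T'/T=Y_0/Y_1$ with $Y_1\subset Y_0$ lattices in an Artin representation. The fibre product of $T'$ and $Y_0$ over $T'/T$ shows that $u(T')u(Y_1)=u(T)u(Y_0)$, and (a) applies. For (c), a character with values in a finite ring is a specialization of the tautological character over $\cO[B]$, for some finite abelian quotient $B$. An element of $\cO[B]$ is determined by its values at the characters of $B$.
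\end{proof}

\subsection{Derivatives}

Let $T$ be a family over $R$ and $c$ a $1$-cocycle with values in $\End_R T$. Letting $g$ act by $(1+\epsilon c(g))g$ gives a family $T_c$ over $R[\epsilon]/(\epsilon^2)$. We write
\[ u(T_c)=u(T)\,(1+\epsilon\lambda_T(c)).\]
Base change from $R[\epsilon_1,\epsilon_2]/(\epsilon_1,\epsilon_2)^2$ shows that $\lambda_T:H^1(\cG,\End T)\to R$ is $R$-linear. It commutes with base change and is invariant under automorphisms of $T$. If $c$ is block triangular for a decomposition $T=T_1\oplus T_2$, then $\lambda_T(c)$ is the sum of the values on the two diagonal blocks.

\begin{lemma}\label{lem:trace}
If $a:T_1\to T_2$ is equivariant and $c$ is a cocycle with values in $\Hom(T_2,T_1)$, then $\lambda_{T_2}(ac)=\lambda_{T_1}(ca)$.
\end{lemma}

\begin{proof}
On $T_1\oplus T_2$ we have $(1+a)c(1-a)=c+ac-ca-aca$, and $\lambda$ vanishes on the off-diagonal cocycles $c$ and $aca$.
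\end{proof}

\begin{lemma}\label{lem:regular}
Let $G$ be a finite quotient of $\cG$, and $C\subset G$ a cyclic subgroup with preimage $H$. Suppose that $u_H$ is trivial on families of rank one. Let $Q=R[G]$, and let $r_\sigma$ be right multiplication by $\sigma$. Then $\lambda_Q(c\,r_\sigma)=0$ for every $\sigma\in C$ and every cocycle $c$ whose values are diagonal in the basis $G$.
\end{lemma}

\begin{proof}
Put $R'=R[C]$ and $Q'=Q\otimes_RR'$. Let $T'$ be $R[G]$, made into an $R'$-module by right multiplication. Define equivariant $R'$-linear maps
\[ a:Q'\to T',\quad e\otimes\sigma\mapsto e\sigma,\qquad\qquad b:T'\to Q',\quad e\mapsto\sum_{\sigma\in C}e\sigma\otimes\sigma^{-1}.\]
The values of $acb$ are multiplications by functions on $G/C$. So both $T'$ and $T'_{acb}$ are induced from characters of $H$, and $\lambda_{T'}(acb)=0$. Since $ba=\sum r_\sigma\otimes\sigma^{-1}$, Lemma \ref{lem:trace} gives
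\[ 0=\lambda_{Q'}(cba)=\sum_{\sigma\in C}\lambda_Q(c\,r_\sigma)\,\sigma^{-1}\quad\text{in }R[C].\]
Each $\lambda_Q(c\,r_\sigma)$ lies in $R$, so each vanishes.
\end{proof}

\subsection{The integral logarithm}

Suppose now that $\cG$ is pro-$p$ and that $\cO$ is unramified, with Frobenius $\vp$. Extend $\tr\tau\mapsto\log u(\tau)$ linearly from Artin characters to a functional $\cL_u$. By Galois equivariance it sends class functions into $E$. Put
\[ \Gamma_u(f)=\cL_u(f)-p^{-1}\vp\big(\cL_u(f\circ[p])\big).\]
We call $\Gamma_u$ \emph{integral} if it sends all class functions into $\cO$. Clearly $\Gamma_{j_*u}(f)=\Gamma_u(f\circ j)$.

For a class function $f$ on an open subgroup $H$, let $I_jf(g)=\sum f(a^{-1}g^{p^j}a)$, where $aH$ runs over representatives of the orbits of length $p^j$ of $g$ on $\cG/H$. Thus $I_0=\Ind_H^\cG$. Splitting the orbits of $g$ into orbits of $g^p$ gives
\begin{equation}\label{eq:orbits}
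(I_0f)\circ[p]=I_0(f\circ[p])+pI_1f,\qquad (I_jf)\circ[p]=pI_{j+1}f\quad(j\ge1).
\end{equation}
Since $\cL_{u_H}=\cL_u\circ I_0$, we obtain the restriction formula of Oliver and Taylor,
\begin{equation}\label{eq:res}
\Gamma_{u_H}(f)=\sum_{j\ge0}\vp^j\big(\Gamma_u(I_jf)\big).
\end{equation}

\begin{proposition}\label{prop:log}
The functional $\Gamma_u$ is integral if and only if there is $y\in\Lambda_\cO(\cG)^\times$ with $u=\det_y$ on all Artin representations.
\end{proposition}

\begin{proof}
By compactness we may assume that $\cG=P$ is finite. Regard $\Gamma_u$ as a linear combination $\sum a_g[g]$ of conjugacy classes. By \cite[Theorems 6.2 and 6.6]{oliver}, the combinations arising from invariants $\det_y$ are exactly those with $a_g\in\cO$ and $\prod g^{\tr_{\cO/\Zp}a_g}=1$ in $P^{\mathrm{ab}}$. This proves the ``if'' part.

Conversely, let $\Gamma_u$ be integral. Dividing by some $\det_y$, we make $u$ trivial on characters of degree one; the product condition then holds. Dividing again, we make $\Gamma_u=0$. Then $\cL_u=0$, because the operator $a[g]\mapsto\vp(a)[g^p]$ preserves a lattice and so does not have the eigenvalue $p$. Hence for every subgroup $H$ the unit $u_H(\cO[H^{\mathrm{ab}}])$ of $\cO[H^{\mathrm{ab}}]$ is torsion. By \cite[Theorem 7.3]{oliver} it is $a_Hh_H$, with $a_H\in\cO^\times$ a root of unity and $h_H\in H^{\mathrm{ab}}$. Dividing by the determinant of a lift of $a_Ph_P$ to $\cO^\times\cdot P$, we may assume $a_Ph_P=1$.

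Suppose that $a_Hh_H=1$ and that $H'\subset H$ has index $p$. Then $u_H$ is trivial on families of rank one, so $a_{H'}=u_H(\Ind_{H'}^H1)=1$. For $\xi:H'\to\ZZ/p^n$, the family $\Ind_{H'}^H(1+\epsilon\xi)$ is a deformation of $(\cO/p^n)[H/H']$ by a diagonal cocycle, and its invariant is $1+\epsilon\xi(h_{H'})$. Lemma \ref{lem:regular}, with $\sigma=1$, gives $\xi(h_{H'})=0$. So $h_{H'}=1$. By induction all $a_Hh_H$ are trivial, and every irreducible representation of $P$ is monomial.
\end{proof}

\section{Construction of the unit}\label{sect:construction}

\subsection{Test functions}

The goal of this section is the following result.

\begin{theorem}\label{thm:artin}
Let $K$ be a number field or a local field, and let $\cO$ be unramified. For every invariant $u$ of $G_K$ there is $y\in\Lambda_\cO(G_K)^\times$ with $u=\det_y$ on all Artin representations.
\end{theorem}

For $m\ge1$, let $A_m$ be the group of affine maps $x\mapsto ax+b$ with $a\in1+p^m\Zp$ and $b\in\Zp$.

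\begin{proposition}\label{prop:affine}
Let $B$ be a finite abelian $p$-group. For every invariant $u$ of $A_m\times B$, the functional $\Gamma_u$ is integral.
\end{proposition}

The proof is given in appendix \ref{app}. A \emph{test function} on a pro-$p$ group $H$ is the pull-back of a class function along some continuous homomorphism $H\to A_m\times B$. By the proposition, the integral logarithm of any invariant of $H$ sends test functions into $\cO$.

\subsection{Two decompositions of class functions}

Until the end of \S\ref{sect:integrality}, $\cG=G_F(p)$, where $F$ is a number field or a local field. Since $G_F$ has strict cohomological $p$-dimension $2$, the transfer
\begin{equation}\label{eq:ver}
H^{\mathrm{ab}}\longrightarrow (H'^{\,\mathrm{ab}})^{H}
\end{equation}
is bijective for all open subgroups $H'\trianglelefteq H$ of $\cG$ \cite[3.6.4]{NSW}.

\begin{lemma}\label{lem:stab}
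Let $G=\cG/N$ be finite, let $g\in G$ not be a $p^{k+1}$-th power, and let $H\subset\cG$ be the preimage of $\langle g\rangle$. Then $p^k\one_{[g]}=\Ind_H^\cG f$, where $[g]$ is the conjugacy class of $g$, and $f$ factors through a finite abelian quotient of $H$ and is supported on $gN$.
\end{lemma}

\begin{proof}
The group $W=C_G(g)/\langle g\rangle$ acts on the image of $gN$ in $H^{\mathrm{ab}}$. Let $S$ be the stabilizer of a point. By \eqref{eq:ver} this point is a transfer from the preimage of $S$. Project to $G$, where the transfer to the central subgroup $\langle g\rangle$ is the $|S|$-th power map. We see that $g$ is an $|S|$-th power, so $|S|\le p^k$. By compactness, the same bound holds for the stabilizers on the image of $gN$ in some finite $W$-equivariant quotient $B$ of $H^{\mathrm{ab}}$ which maps onto $\langle g\rangle$. Take $f=\sum_\beta p^k|S_\beta|^{-1}\one_\beta$, where $\beta$ runs over representatives of the $W$-orbits in this image and $S_\beta$ is the stabilizer.
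\end{proof}

Let $\theta:\cG\to1+p\Zp$ be the pro-$p$ part of the cyclotomic character. Let $H$ be open, with fixed field $F_H$ and with $\theta(H)=1+p^m\Zp$. A cocycle $\kappa:H\to\Zp(\theta)$ defines a homomorphism $H\to A_m$, in which $g$ acts by $x\mapsto\theta(g)x+\kappa(g)$. Every homomorphism $H\to\Fp$ lifts to such a cocycle: over $F_H(\mu_p)$ this is Kummer theory, and $[F_H(\mu_p):F_H]$ is prime to $p$.

\begin{lemma}\label{lem:cover}
Let $B$ be a finite abelian quotient of $H$, let $\beta\in B$ not be a $p$-th power, and let $k\ge0$. Then $\one_\beta$ is a finite sum of functions $\Ind_{H'}^H(w\circ[p^k])$, where $w$ is a test function on an open subgroup $H'$ and $w\circ[p^k]$ is supported over $\beta$.
\end{lemma}

\begin{proof}
The map $[p^k]$ is injective on $A_m$, hence a closed embedding on its space of conjugacy classes. So every class function on $A_m$ has the form $w\circ[p^k]$. Consequently a function on $H'$ has the required form if it is a product of
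\begin{itemize}
\item a class function pulled back from some $A_{m'}$, and
\item a function of finitely many finite-order characters which are $p^k$-th powers of characters of $H'$.
\end{itemize}

There is a finite set $S(B)$ of finite places $v$ of $F_H$, each with $\mu_p\subset F_{H,v}$, having the following property. If all local degrees of $F_{H'}/F_H$ above $S(B)$ are divisible by $p^{2k}$, then all characters of $B$ are $p^k$-th powers on $H'$. (A local field is regarded as having one place.) Indeed, the obstructions lie in $H^2(F_H,\ZZ/p^k)$, and such classes satisfy the Hasse principle since $p$ is odd. Take for $S(B)$ the places where some obstruction is non-zero. Local restriction is dual to the norm on $p^k$-th roots of unity, which is trivial for an extension of degree divisible by $p^{2k}$.

Choose a homomorphism $B\to\Fp$ not killing $\beta$, and lift it to a cocycle $\kappa$. Let $H_i\subset H$ be the subgroup on which $\theta\equiv1\bmod p^{m+i}$. On $H_i$ the map $\kappa\bmod p^{m+i}$ is a homomorphism, and conjugation by $a\in H$ multiplies it by $\theta(a)$. Choose representatives $X_i$ for the free action of $H/H_i$ on $(\ZZ/p^{m+i})^\times$, and put $f_i=\one_\beta\cdot\one_{\kappa\in X_i}$ on $H_i$. As $\kappa$ takes unit values over $\beta$, for every $j$ we have
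\[ \one_\beta=\Ind_{H_j}^Hf_j+\sum_{i<j}\Ind_{H_i}^H\big(f_i\cdot\one_{H_i\smallsetminus H_{i+1}}\big).\]
Local degrees are unbounded in the cyclotomic tower. So we may fix $j$ such that $f_j$ has the required form.

For $i<j$, the function $f_i$ factors through a finite abelian quotient $B_i$ of $H_i$. Choose a cocycle $\kappa'$ on $H_i$ whose localization at each $v\in S(B_i)$ is congruent modulo $p$ to the Kummer class of a uniformizer. To obtain one, use weak approximation in $F_{H_i}(\mu_p)$, where these places split completely, and corestrict. A uniformizer does not become a $p$-th power in the local cyclotomic tower. Hence, for the affine action of $H_i$ on $\Qp$ defined by $\kappa'$, every decomposition group above $S(B_i)$ contains all translations by $\Zp$.

The group $H_i$ permutes the cosets $D$ of $p^{2k}\Zp$ in $p^{-m-i}\Zp$. Let $H_D$ be the stabilizer of $D$. The local degrees of its fixed field above $S(B_i)$ are lengths of orbits of decomposition groups, so they are divisible by $p^{2k}$. Each $g\in H_i\smallsetminus H_{i+1}$ has exactly one fixed point in $\Qp$, and it lies in $p^{-m-i}\Zp$. Let $e_D$ be the characteristic function of the set of such $g$ whose fixed point lies in $D$. This is a class function on $H_D$, pulled back from the affine group of $D$, a copy of $A_{m+i}$. Summing over representatives of the orbits, we get
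\[ f_i\cdot\one_{H_i\smallsetminus H_{i+1}}=\sum_D\Ind_{H_D}^{H_i}(f_i\,e_D),\]
and each $f_ie_D$ has the required form.
\end{proof}

\subsection{Integrality}\label{sect:integrality}

\begin{proposition}\label{prop:integral}
For every invariant $u$ of $\cG=G_F(p)$, the functional $\Gamma_u$ is integral.
\end{proposition}

\begin{proof}
Let $\cG^{(k)}$ be the closed set of $p^k$-th powers. We show by induction on $k$ that $\Gamma_u(f)\in\cO$ whenever $f$ vanishes on $\cG^{(k)}$. This suffices, since every class function is constant on some $\cG^{(k)}$ and constants are test functions. The case $k=0$ is trivial.

Assume the assertion for $k$. Let $\cC$ be the module of class functions vanishing on $\cG^{(k+1)}$. Let $\cT\subset\cC$ be spanned by the functions vanishing on $\cG^{(k)}$ together with the functions $\Ind_H^\cG w$, where $w$ is a test function vanishing on $H\cap\cG^{(k+1)}$. For such $w$ and $j\ge1$, the function $I_jw$ vanishes on $\cG^{(k)}$. So \eqref{eq:res} and Proposition \ref{prop:affine} give $\Gamma_u(\cT)\subset\cO$. By Lemma \ref{lem:stab} we have $p^k\cC\subset\cT$. It therefore remains to prove that $\cC=\cT+p\cC$.

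Let $f\in\cC$ factor through $G=\cG/N$. Then $f\circ[p^k]$ is a combination of functions $\one_{[h]}$, where $h^{p^k}$ is not a $p^{k+1}$-th power in $G$. In particular $h$ is not a $p$-th power. Apply Lemma \ref{lem:stab} to $h$, with $0$ in place of $k$. The elements $\beta$ occurring there map to a generator of $\langle h\rangle\ne1$, so Lemma \ref{lem:cover} applies to them. We find
\[ \one_{[h]}=\sum\Ind_{H'}^\cG(w\circ[p^k]),\]
with $H'\subset\langle h\rangle N$ and with $w\circ[p^k]$ supported on $hN$. We may multiply each $w$ by $\one_{h^{p^k}N}$. It remains a test function, and now $\Ind w\in\cT$. By \eqref{eq:orbits}, $\Ind(w\circ[p^k])\equiv(\Ind w)\circ[p^k]\bmod p$.

Thus, after subtracting an element of $\cT$, we may assume that $f$ is divisible by $p$ on $\cG^{(k)}$. Then $f$ is the sum of an element of $p\cC$ and a function vanishing on $\cG^{(k)}$.
\end{proof}

\subsection{Descent to the full Galois group}

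\begin{proof}[Proof of Theorem \ref{thm:artin}]
By compactness it is enough to treat the Artin representations of one finite quotient $G$. The quotient of $\cO[G]$ by its radical is a product of matrix algebras over finite fields. Dividing $u$ by a suitable $\det_y$, we can therefore make it trivial on all simple modules in characteristic $p$. Then every $u(\tau)$ is a principal unit.

Let $\cO'/\cO$ be unramified and contain all roots of unity of order prime to $p$ dividing $|G|$, and let $E'$ be its fraction field. Let $C\times P\subset G$ be $p$-elementary, with fixed field $F$. For a character $\psi$ of $C$, apply Propositions \ref{prop:integral} and \ref{prop:log} to the invariant $T\mapsto u_{G_F}(\psi\otimes T)$ of $G_F(p)$. Since $\cO'[C\times P]=\prod_\psi\cO'[P]$, it follows that $u_{G_F}$ agrees on the Artin representations of $C\times P$ with the determinant of a unit of $\cO'[C\times P]$.

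By the Witt--Berman theorem \cite[\S12.6]{serre}, there is $d$ prime to $p$ with $d\cdot1=\sum\Ind_H^G\alpha_H$. Here $H$ is $p$-elementary and $\alpha_H$ is a virtual representation over $E'$. Hence
\[ u(\tau)^d=\prod_H u_H(\alpha_H\otimes\tau|_H).\]
Tensoring with a lattice acts on $K_1(\cO'[H])$, so each factor is the determinant of a unit of $\cO'[G]$. Such determinants form a closed group, and $u$ takes values in a pro-$p$ group. So $u$ itself is such a determinant on the Artin representations of $G$. Finally, a determinant of a unit of $\cO'[G]$ which is equivariant for $\Gal(\overline E/E)$ is the determinant of a unit of $\cO[G]$, by Taylor's fixed point theorem \cite[Chapter 8]{taylor}.
\end{proof}

\begin{remark}
Families induced from characters do not suffice for this theorem. Let $t\in A_1$ be translation by $1$. For an irreducible Artin representation $\tau$ of $A_1$, let $z(\tau)$ be the scalar $\tau(t^p)\in\mu_p$ if $\dim\tau=p$, and $1$ otherwise; extend $z$ multiplicatively. Decomposing under $t^p$ shows that $z(\Ind_H^{A_1}\chi)$ is $\chi(t^p)$ if $H$ has index $p$, and $1$ otherwise. So $z$ is given by a unit of $\Lambda_{\Zp}(H^{\mathrm{ab}})$ for every $H$. But $z$ is not a determinant, by \cite[Theorem 7.3]{oliver}, since it is torsion and trivial in degree one.
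\end{remark}

\section{Evaluation at arbitrary families}\label{sect:evaluation}

\subsection{Setup}

From now on $\cO$ may be ramified.

\begin{definition}
An invariant is null if it is trivial on all Artin representations. A family is negligible on $\cG$ if every null invariant of $\cG$ over $\cO$ is trivial on it. The group $\cG$ is rigid if, for every $\cO$, every null invariant is trivial.
\end{definition}

If $u$ is null, then so are $j_*u$, $u_H$ and the twists of $u$ by Artin lattices. In particular, pull-backs of negligible families are negligible. A null invariant is trivial over finite fields, because the decomposition map is surjective. Its values over finite rings therefore have $p$-power order. The group $\Zp$ is rigid: its framed deformation rings are power series rings, and its representations over $\overline E$ are extensions of characters, to which Lemma \ref{lem:basic}(c) applies.

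\begin{lemma}\label{lem:compact}
If a relation $\prod_iu(T_i)^{n_i}=1$ holds for all null invariants of $\cG$ over $\cO$, then it holds for all null invariants of every sufficiently large finite quotient of $\cG$.
\end{lemma}

\begin{proof}
The null invariants of a finite quotient which violate the relation form a closed subset of a product of finite groups. If all these compact sets were non-empty, a point of their inverse limit would be a null invariant of $\cG$ violating the relation.
\end{proof}

\begin{lemma}\label{lem:brauer}
Let $u$ be null and $T$ a family. After enlarging $\cO$, the unit $u(T)$ is a product of powers of units $u'(T')$ of the following kind: $u'$ is a null invariant of an open subgroup $H$ containing the kernel of $T$, and $T'$ is a direct summand of $\psi^{-1}\otimes T|_H$ on which $H$ acts through a $p$-group, where $\psi$ is a character of order prime to $p$.
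\end{lemma}

\begin{proof}
Let $G$ be the image of $\cG$ on $T$. By Brauer's theorem, some multiple $d\cdot1$ with $p\nmid d$ is an integral combination of representations induced from characters $\chi$ of $p$-elementary subgroups $C\times P$. Decompose $T$ into eigenspaces for the characters $\psi$ of $C$, and take $u'=u_H(\chi\psi\otimes-)$. The exponent $d$ can be removed because $u(T)$ has $p$-power order.
\end{proof}

In particular, a group is rigid if the maximal pro-$p$ quotients of all its open subgroups are rigid.

\subsection{Free products}

In this subsection, free products and completions may be taken either among all profinite groups or among pro-$p$ groups.

\begin{lemma}\label{lem:deriv}
Let $u$ be null and let $T$ be a family. Then $\lambda_T$ vanishes on
\begin{enumerate}[(a)]
\item corestrictions from any open normal subgroup $N$ acting trivially on $T$;
\item cocycles which are zero on $\cG_1$ and a coboundary on $\cG_2$, if $\cG=\cG_1*\cG_2$.
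\end{enumerate}
\end{lemma}

\begin{proof}
Put $G=\cG/N$. The $\cG$-module $\End R[G]$ is the direct sum, over $\sigma\in G$, of the modules of diagonal matrices multiplied by $r_\sigma$. So $\lambda_{R[G]}=0$ by Lemmas \ref{lem:regular} and \ref{lem:basic}(c). Hence $\lambda_Q=0$ for $Q=\Ind_N^\cG T$, which is a sum of copies of $R[G]$.

Let $a:Q\to T$ and $b:T\to Q$ be the adjunction maps. By Lemma \ref{lem:trace}, $\lambda_T(acb)=\lambda_Q(cba)=0$ for every cocycle $c$ with values in $\End Q$. Taking $c$ with values in $\Ind_N^\cG\End T$ gives (a). The maps $a$ and $b$ split $R$-linearly, so any $X\in\End T$ equals $a\widetilde Xb$ for some $\widetilde X$. Taking $c$ to be zero on $\cG_1$ and the coboundary of $\widetilde X$ on $\cG_2$ gives (b).
\end{proof}

For a representation $T$ of $\cG_1*\cG_2$, let $T^{(i)}$ be the same module with the given action of $\cG_i$ and the trivial action of the other factor.

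\begin{lemma}\label{lem:rotate}
Let $\cG$ be the completion of a free product of finitely many finite or infinite cyclic groups. Let $T$ be a family over a local ring $R$ with the same residue field as $\cO$. Suppose that $\cG$ acts through a $p$-group, and that the restriction of $T$ to each finite factor is the base change of an $\cO$-lattice. Then $T$ is negligible.
\end{lemma}

\begin{proof}
Choose a surjection $\cO[[x_1,\dots,x_s]]\to R$. Lift the matrices of the free generators, and the matrices identifying $T$ with the base changes of the lattices. This lifts $T$ to the power series ring. It thus suffices to show that $u(V)=1$ for null $u$ and for every representation $V$ over $\overline E$ with pro-$p$ image. This is true if there is only one factor. By induction it is enough to prove $u(V)=u(V^{(1)})u(V^{(2)})$ for a decomposition $\cG=\cG_1*\cG_2$.

The reduction of $V$ is unipotent. Enlarging $\cO$ and conjugating by a diagonal matrix, we find a lattice on which $\cG$ acts trivially modulo $\pi^3$, for some non-zero $\pi$ in the maximal ideal.

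Consider any pair $(\rho_1,\rho_2)$ of representations of $\cG_1$ and $\cG_2$ of the same rank which are trivial modulo $\pi^3$, and any integral matrix $X$ with $X^2=0$. The pair
\[ \big(\rho_1,\ (1+\pi^{-1}xX)\,\rho_2\,(1-\pi^{-1}xX)\big)\]
is a residually trivial representation of $\cG$ over $\cO[[x]]$. Its derivative in $x$, multiplied by $\pi$, is a cocycle as in Lemma \ref{lem:deriv}(b). So its invariant is a power series with zero derivative, and has the same value at $x=0$ and $x=\pi$. In other words, conjugating $\rho_2$ by $1+X$ does not change $u$.

Apply this to the sum of $V$ and a trivial representation of the same dimension. As in Whitehead's lemma, the block matrix $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ is a product of three matrices $1+X$. Conjugating the action of $\cG_2$ by it produces $V^{(1)}\oplus V^{(2)}$.
\end{proof}

\begin{proposition}\label{prop:free}
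For every null invariant $u$ of $\cG_1*\cG_2$ and every family $T$,
\[ u(T)=u(T^{(1)})\,u(T^{(2)}).\]
In particular, free pro-$p$ groups are rigid.
\end{proposition}

\begin{proof}
We may assume that the $\cG_i$ are finite. Dividing $u$ by the null invariant $T\mapsto u(T^{(1)})u(T^{(2)})$, we may assume that it is trivial on families on which one factor acts trivially. We must then show that $u(T)=1$.

Embed $T|_{\cG_1}$ in a free $R[\cG_1]$-module, with an $R$-free complement $S$. Let $\cG_2$ act on $T\oplus S$ by the given action on $T$ and trivially on $S$. The new family is an extension by $T$ of a family with trivial $\cG_2$-action, so it has the same invariant as $T$. Repeat this with the factors exchanged. We reach a family whose restrictions to both factors are permutation modules.

In the pro-$p$ case Lemma \ref{lem:rotate} now applies. In the profinite case it applies to each of the families $T'$ of Lemma \ref{lem:brauer}. Indeed, by Kurosh's theorem the subgroups $H$ are completions of free products of the required kind, with finite factors conjugate into the $\cG_i$. Moreover, once $\cO$ and $R$ have the same residue field, direct summands of permutation modules over $R$ are base changes of $\cO$-lattices, since idempotents lift.
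\end{proof}

\subsection{Local fields}

We use two results on the framed deformation rings of a local field $F/\QQ_\ell$. They are flat over $\cO$ and reduced, by \cite[Theorem 2.5]{shotton} for $\ell\ne p$ and by \cite{BIP} for $\ell=p$. For $\ell=p$ they are also normal, and for large $\cO$ the determinant and class field theory identify their irreducible components with the characters of $\mu_{p^\infty}(F)$ \cite{BIP}.

\begin{theorem}\label{thm:local}
For a local field $F$, the groups $G_F(p)$ and $G_F$ are rigid.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:brauer} it suffices to treat $G_F(p)$, for all $F$. If $\mu_p\not\subset F$, this group is free. So suppose that $\mu_p\subset F$, and let $u$ be null. By flatness and reducedness we need only show that $u(V)=1$ for representations $V$ over $\overline E$. If $\ell\ne p$, every irreducible constituent of $V$ is a twist of an Artin representation by a character, and Lemma \ref{lem:basic}(c) applies.

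Let $\ell=p$. Choosing a lattice with trivial reduction, we view $V$ as a point of the framed deformation space of the trivial representation. On this space $u$ is a function. Each component contains an Artin point $x=\chi\oplus1\oplus\dots\oplus1$. We claim that $u$ has zero derivative at all points near $x$ in the generic fibre. Granting this, $u$ equals $1$ near $x$. The coordinate ring of the component is a domain, so it embeds in its completed local ring at $x$, and $u=1$ on the whole component.

Fix $g$ with $c=\log\theta(g)\ne0$. At points $V$ near $x$, all eigenvalues $\alpha$ of $g$ satisfy $|\log\alpha|<|c|$. Let $G_\infty$ be the image of $G_F$ on $V\oplus\Qp(1)$, and $\mathfrak g$ its Lie algebra. The eigenvalues of $\log g$ have absolute value $|c|$ on $(\End V)(1)$, and smaller absolute value on $\mathfrak g$. So $\log g$ acts invertibly on the complex $\Hom(\bigwedge^\bullet\mathfrak g,(\End V)(1))$. This action is homotopic to zero, so the complex is acyclic. By Lazard \cite{lazard}, the groups $H^i(G_\infty,(\End T)(1))$ are therefore finite for a lattice $T\subset V$.

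Put $T_n=T/p^n$, and let $N_n$ be the kernel of the action on $T_n$ and $\mu_{p^n}$. The kernel of restriction from $G_F$ to $N_n$ on $H^1(-,(\End T_n)(1))$ embeds in $H^1(G_\infty,(\End T_n)(1))$. It is thus killed by some $p^e$ independent of $n$. By local duality, $p^e$ kills the cokernel of corestriction on $H^1(-,\End T_n)$. Lemma \ref{lem:deriv}(a) gives $p^e\lambda_{T_n}=0$ for all $n$, which proves the claim.
\end{proof}

\subsection{Number fields}

We begin with families which are independent of the $p$-th roots of unity.

\begin{proposition}\label{prop:neukirch}
Let $F$ be a number field and $T$ a family for $G_F$ whose splitting field does not contain $\mu_p$. Then $T$ is negligible.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:brauer} we may assume that $T$ factors through a finite $p$-group $P=\Gal(L/F)$ and that $\mu_p\not\subset F$. Then $\mu_p\not\subset L$.

For each ramified place $v$, Theorem \ref{thm:local} and Lemma \ref{lem:compact} give a finite $p$-quotient $P_v$ of $G_{F_v}$, mapping to $P$, on which $T$ is negligible. Likewise, for each $x\in P$ there is a finite cyclic $p$-group mapping onto $\langle x\rangle$ on which $T$ is negligible. By Proposition \ref{prop:free}, $T$ is negligible on the free pro-$p$ product of all these groups. Hence it is negligible on some finite quotient $\widetilde P$ of this product which maps onto $P$.

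The problem of lifting $G_F\to P$ to $\widetilde P$ is solvable at every place: by construction at the ramified ones, and trivially at the others. Its kernel is solvable, of order prime to the number of roots of unity in $L$. By Neukirch's theorem (\cite{neukirch}, \cite[9.5.5]{NSW}), such an embedding problem has a global solution. Thus $T$ is the pull-back of a negligible family.
\end{proof}

\begin{lemma}\label{lem:hilbert}
Let $K$ be a number field, $\rho:G_K\to G$ a homomorphism to a finite group, and $L/K$ a finite extension on which $\rho$ is trivial. Let $\widetilde G\to G$ be a split surjection of finite groups, with kernel $N$. Then there are an extension $F/K$ of degree prime to $p$, linearly disjoint from $L$, and a lift $s:G_F\to\widetilde G$ of $\rho|_{G_F}$ with $s(G_{FL})=N$.
\end{lemma}

\begin{proof}
Let $U$ be the open subset of the regular representation on which $\widetilde G$ acts freely, and let $X$ be the twist of the $G$-variety $U/N$ by $\rho$. It is smooth and geometrically integral. A point of $X(F)$, together with a geometric point $z$ of $U$ above it, defines a lift $s$ of $\rho|_{G_F}$ by $\sigma z=s(\sigma)^{-1}z$.

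The splitting lifts $\rho$ to $\widetilde G$. The corresponding twist of $U$ maps to $X$, and it is open in an affine space by Hilbert's Theorem 90. So $X$ has a rational point. Let $\delta$ be the degree of a projective closure of $X$. A general linear projection to a projective space of dimension $\dim X$ has degree $\delta$. If $\delta>1$, projecting first from the smooth rational point gives a rational map of degree $\delta-1$. Hence $K(X)$ has degree $d$ prime to $p$ over some rational function field $K(t_1,\dots,t_n)$.

By Hilbert's irreducibility theorem, we can specialize the $t_i$ in $K$ so that $L(U)$ specializes to a field of the same degree $d\,[L:K]\,|N|$. The corresponding closed point of $X$ has the required properties.
\end{proof}

\begin{proposition}\label{prop:sylow}
Let $K$ be a number field not containing $\mu_p$. Every family $T$ for $G_K$ is negligible on a Sylow pro-$p$ subgroup.
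\end{proposition}

\begin{proof}
Let $T$ factor through $\rho:G_K\to G$, with $G$ finite. Let $r_1,r_2:G*G\to G$ be the two retractions, and let $\nabla$ be the identity on both factors. By Proposition \ref{prop:free} and Lemma \ref{lem:compact}, these three maps factor through a finite quotient $\widetilde G$ whose null invariants satisfy
\begin{equation}\label{eq:fold}
u(\nabla^*T)=u(r_1^*T)\,u(r_2^*T).
\end{equation}
Apply Lemma \ref{lem:hilbert} to $r_1:\widetilde G\to G$, with $L\supset\mu_p$. Then $\mu_p\not\subset F$. The kernel of $r_1$ contains the second factor, so $r_2s$ and $\nabla s$ remain surjective on $G_{F(\mu_p)}$. Their splitting fields therefore do not contain $\mu_p$. By Proposition \ref{prop:neukirch}, $(r_2s)^*T$ and $(\nabla s)^*T$ are negligible on $G_F$. Applying \eqref{eq:fold} to push-forwards along $s$, we see that $T|_{G_F}=(r_1s)^*T$ is negligible too. Finally, $G_F$ contains a Sylow pro-$p$ subgroup of $G_K$.
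\end{proof}

Induction theorems also involve elements of order prime to $p$. The next lemma deals with these.

\begin{lemma}\label{lem:hyper}
Let $K$ be a number field and $D=C\rtimes P$ a closed subgroup of $G_K$, where $P$ is pro-$p$ and $C\ne1$ is procyclic of order prime to $p$. Then either $\operatorname{cd}_pD\le1$, or $D$ lies in the decomposition group of a finite place.
\end{lemma}

\begin{proof}
Write $H^2(-)$ for cohomology with coefficients in $\Fp$, and let $\Omega$ be the fixed field of $D$. If $\operatorname{cd}_pD>1$, then $H^2(\Omega)=H^2(P)\ne0$. Over each sufficiently large number field in $\Omega$, a given non-zero class is locally non-zero at a finite non-empty set of places. Passing to the limit gives a finite place $v$ of $\Omega$ with $H^2(\Omega_v)\ne0$.

Let $C'\subset C$ be open, and let $\Omega'$ be the fixed field of $C'P$. Restriction $H^2(\Omega)\to H^2(\Omega')$ is bijective, as both groups equal $H^2(P)$. Choose $w\mid v$ in $\Omega'$ of local degree prime to $p$, and suppose that there is another place $w'\mid v$. Then $H^2(\Omega'_{w'})\ne0$, since corestriction is surjective in the top degree. By Poitou--Tate duality, $H^2$ of a number field surjects onto any finite sum of the local groups. So some class in $H^2(\Omega')$ vanishes at $w$ but not at $w'$. This class comes from $\Omega$. Vanishing at $w$, it vanishes at $v$ and hence at $w'$, a contradiction.

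Thus $v$ has only one extension to $\Omega'$. For a place $\bar v\mid v$ of $\overline K$, the decomposition group of $\bar v$ in $D$ is therefore transitive on $D/C'P$. This set has order prime to $p$, so the intersection of that group with $C$ is already transitive. As $C'$ is arbitrary, $C$ fixes $\bar v$. Since $C$ is normal in $D$, it also fixes $x\bar v$ for every $x\in D$. Decomposition groups of distinct places of $\overline K$ intersect trivially \cite[12.1.3]{NSW}, so $x\bar v=\bar v$.
\end{proof}

\begin{theorem}\label{thm:global}
If $K$ is a number field not containing $\mu_p$, then $G_K$ is rigid.
\end{theorem}

\begin{proof}
Fix $\cO$ and a family $T$. Then $T$ is negligible on every closed subgroup $D=C\rtimes P$, with $P$ pro-$p$ and $C$ procyclic of order prime to $p$. For $C=1$ this follows from Proposition \ref{prop:sylow}. For $C\ne1$ we use Lemma \ref{lem:hyper}. Decomposition groups are rigid by Theorem \ref{thm:local}. Groups with $\operatorname{cd}_p\le1$ are rigid by Lemma \ref{lem:brauer} and Proposition \ref{prop:free}, because their open subgroups have free maximal pro-$p$ quotients.

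Call a $p$-hyperelementary subgroup of a finite quotient of $G_K$ \emph{bad} if $T$ is not negligible on its preimage. The image of a bad subgroup in a smaller quotient is bad. If every finite quotient had a bad subgroup, an inverse limit of such subgroups would be a group $D$ as above. But by Lemma \ref{lem:compact}, $T$ is negligible on $DN/N$, and hence on $DN$, for all small open normal subgroups $N$ of $G_K$. So some finite quotient $G$ has no bad subgroup.

By Solomon's induction theorem \cite[Theorem 8.10]{isaacs}, $d\cdot1=\sum n_H\Ind_H^G1$ with $p\nmid d$ and with all $H$ $p$-hyperelementary. Identify each $H$ with its preimage. For null $u$, Lemma \ref{lem:basic}(a) gives
\[ u(T)^d=\prod_Hu_H(T|_H)^{n_H}=1.\]
Since $u(T)$ has $p$-power order, $u(T)=1$.
\end{proof}

Theorems \ref{thm:artin}, \ref{thm:local} and \ref{thm:global} together give the result announced in the introduction.

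\begin{theorem}\label{thm:main}
Let $p$ be odd and $\cO$ unramified. Let $K$ be a local field, or a number field not containing $\mu_p$. Then every invariant of $G_K$ over $\cO$ equals $\det_y$, on all families, for some $y\in\Lambda_\cO(G_K)^\times$.
\end{theorem}

\section{Zeta- and epsilon-isomorphisms}\label{sect:conj}

\subsection{The global conjecture}

We use the determinant functor $\Det_\Lambda$ of \cite[\S1.2]{FK}. A ring $\Lambda$ with Jacobson radical $J$ is \emph{adic} if $\Lambda=\varprojlim\Lambda/J^n$ and each $\Lambda/J^n$ is finite of $p$-power order. Let $T$ be a finitely generated projective $\Lambda$-module with a continuous action of $G_\QQ$, unramified on a dense open subscheme $U$ of $\operatorname{Spec}\ZZ[1/p]$. Put
\[ \Delta_\Lambda(T)=\Det_\Lambda R\Gamma_c(U,T)^{-1}.\]
We recall the following facts from \cite[\S\S1.5, 1.6, 2.1 and Proposition 2.3.7]{FK}. The object $\Delta_\Lambda(T)$ is canonically independent of $U$, commutes with base change, and admits trivializations. These form a torsor under $K_1(\Lambda)=\varprojlim K_1(\Lambda/J^n)$. Moreover
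\begin{equation}\label{eq:sk1}
\varprojlim_G SK_1(\Zp[G])=0,
\end{equation}
where $G$ runs over the finite quotients of $G_\QQ$, or those of $G_{\Qp}$.

A \emph{system} is a choice of trivializations $\zeta_\Lambda(T):\Det_\Lambda(0)\to\Delta_\Lambda(T)$ for all $(\Lambda,T)$ which is
\begin{enumerate}[(i)]
\item multiplicative in exact sequences, and
\item compatible with $Y\otimes_\Lambda-$, for continuous $(\Lambda',\Lambda)$-bimodules $Y$ which are finitely generated and projective over $\Lambda'$.
\end{enumerate}
A \emph{commutative system} is defined in the same way, for commutative $\Lambda$ only and with (ii) required only for ring homomorphisms. Conjecture 2.3.2 of \cite{FK} asserts that there is a unique system with the following interpolation property:
\begin{enumerate}[(iii)]
\item if $T$ is a lattice in a $\lambda$-adic realization of a motive $M$, with $\lambda\mid p$, then $\zeta(T)$ induces the trivialization defined by the leading term of $L(M,s)$ at $s=0$.
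\end{enumerate}
Kato's conjecture \cite[Conjecture 3.2.2]{kato1}, in the form we use, asserts that there is a commutative system satisfying (iii). Both statements presuppose the conjectures on motives needed to formulate (iii). These play no role below.

\begin{theorem}\label{thm:zeta}
Let $p$ be odd. Every commutative system extends uniquely to a system. In particular, Kato's conjecture is equivalent to Conjecture 2.3.2 of Fukaya and Kato.
\end{theorem}

\begin{proof}
For $n\ge1$ and a finite quotient $G$ of $G_\QQ$, let $\Lambda_{n,G}=(\ZZ/p^n)[G]$. Let $\mathbf T_{n,G}$ be the free module of rank one on which $g$ acts by right multiplication by $g^{-1}$. The trivializations of $\Delta(\mathbf T_{n,G})$ form an inverse system of non-empty finite sets, so we can choose a compatible collection $z=(z_{n,G})$.

Suppose that $\Lambda$ is finite. For large $n$ and $G$, the rule $t\cdot g=g^{-1}t$ makes $T$ a $(\Lambda,\Lambda_{n,G})$-bimodule, and $T\cong T\otimes_{\Lambda_{n,G}}\mathbf T_{n,G}$. Put $z_\Lambda(T)=T\otimes z_{n,G}$, and pass to the limit for general $\Lambda$. Property (ii) holds by construction. For (i), represent $R\Gamma_c(U,\mathbf T_{n,G})$ by a bounded complex $C^\bullet$ of projective modules, and $z_{n,G}$ by a stable isomorphism between its even and odd parts. Then $T\otimes C^\bullet$ computes $R\Gamma_c(U,T)$ functorially. Tensoring the stable isomorphism with an exact sequence gives an isomorphism of exact sequences, which proves (i). So $z$ defines a system, and by (ii) every system arises in this way.

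Now let $\zeta$ be a commutative system. The ratio $u(T)=\zeta_R(T)/z_R(T)\in R^\times$ is an invariant of $G_\QQ$ over $\Zp$. By Theorem \ref{thm:main} it equals $\det_y$ for some $y$. Let $\iota$ be the anti-involution $g\mapsto g^{-1}$. Multiplying $z$ by $\iota(y)$ multiplies $z_R(T)$ by $\det_y(T)$. The resulting system agrees with $\zeta$ over all finite commutative rings, and hence over all commutative adic rings. Condition (iii) involves only commutative rings, so it is preserved.

Two systems which agree on Artin lattices differ on the modules $\Zp[G]$ by an element of the group \eqref{eq:sk1}. They therefore coincide.
\end{proof}

\begin{corollary}
For odd $p$, Kato's conjecture implies the $p$-part of the equivariant Tamagawa number conjecture of \cite{BF}, for arbitrary orders. Moreover, a commutative system is determined by its values on Artin motives.
\end{corollary}

\begin{proof}
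The conjecture of Fukaya and Kato contains the $p$-part of that of Burns and Flach \cite[\S2.3]{FK}. The second statement is Theorem \ref{thm:global}.
\end{proof}

\begin{remark}
For non-commutative systems, the principle that Artin motives determine all other motives goes back to Huber and Kings \cite{HK}. The construction of $z_\Lambda(T)$ above is based on it. That argument needs group rings as coefficients, and so does not apply to commutative systems.
\end{remark}

\subsection{The local conjecture}

Let $\widetilde\Lambda=W(\overline{\mathbf F}_p)\mathbin{\widehat\otimes}\Lambda$, and let $\xi$ be a basis of $\Zp(1)$. Conjecture 3.4.3 of \cite{FK} asks for trivializations $\varepsilon_{\Lambda,\xi}(T)$, over $\widetilde\Lambda$, of
\[ \Det_\Lambda R\Gamma(\Qp,T)\cdot\Det_\Lambda T.\]
They are subject to six conditions, also recalled in \cite[\S4]{LVZ}: (i) additivity, (ii) base change, (iii) change of $\xi$, (iv) Frobenius equivariance, (v) agreement with the de Rham $\varepsilon$-isomorphisms, and (vi) duality. By Kato's local conjecture we mean the same statement for commutative rings.

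\begin{theorem}\label{thm:eps}
For odd $p$, Kato's local conjecture is equivalent to Conjecture 3.4.3 of Fukaya and Kato.
\end{theorem}

\begin{proof}
Assume the commutative statement, and fix $\xi$. The displayed object admits trivializations over $\Lambda$ \cite[\S3.1]{FK}. So, as before, we can choose trivializations $z_\Lambda(T)$ over $\Lambda$ satisfying (i) and (ii). Let $\sigma\in G_{\Qp}$ be a lift of arithmetic Frobenius fixing $\mu_{p^\infty}$. By Lang's theorem there is a unit $b$ in the commutative ring $W(\overline{\mathbf F}_p)[[\overline{\langle\sigma\rangle}]]$ with $\vp(b)=\sigma^{-1}b$. Its action on $\widetilde\Lambda\otimes T$ defines a class $b(T)\in K_1(\widetilde\Lambda)$, and the trivializations $b(T)z_\Lambda(T)$ satisfy (i), (ii) and (iv).

For finite commutative $R$, the ratio $\varepsilon_{R,\xi}(T)/b(T)z_R(T)$ is fixed by Frobenius, so it lies in $R^\times$. It is an invariant of $G_{\Qp}$. By Theorem \ref{thm:main}, we can modify $z$ so that this ratio is $1$. We put $\varepsilon_{\Lambda,\xi}(T)=b(T)z_\Lambda(T)$, and define the isomorphisms for the other bases of $\Zp(1)$ by (iii). They extend the commutative ones, so (i)--(v) hold.

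Since $b\,\iota(b)$ is fixed by Frobenius, the failure of (vi) is measured by elements of $K_1(\Lambda)$. These are compatible with base change and trivial for commutative rings. They vanish by \eqref{eq:sk1}, as in the uniqueness part of Theorem \ref{thm:zeta}.
\end{proof}

\appendix

\section{Proof of Proposition \ref{prop:affine}}\label{app}

\subsection{Reduction to a congruence}

Here $\cO$ is unramified. Put $q=1+p^m$. The group $A_m$ is generated by $t:x\mapsto x+1$ and $\gamma:x\mapsto qx$, with $\gamma t\gamma^{-1}=t^q$. Let $\cG_k$ be the quotient of $A_m\times B$ by the closed subgroup generated by $t^{p^{m+k}}$. We prove by induction on $k$ that $\Gamma_u$ is integral on class functions of $\cG_k$. The group $\cG_0$ is abelian. On its Artin representations $u$ is the determinant of its own value on the tautological character, which settles $k=0$.

Let $k\ge1$. By Proposition \ref{prop:log} we may divide by some $\det_y$ and assume that $u$ is trivial on the Artin representations of $\cG_{k-1}$. Every irreducible continuous representation of $\cG_{k-1}$ over $\overline E$ is a twist of an Artin representation by a character. So $u$ is trivial on all of them, by Lemma \ref{lem:basic}(c).

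Put $n=p^k$ and $z=t^{p^{m+k-1}}$. Fix $N\ge k$, and let $P=\cG_k/\langle\gamma^{p^N}\rangle$ and $B'=P/\langle t\rangle$. The subgroup $Z=\langle t^n,\gamma^n\rangle\times B$ is central of index $n^2$ in $P$. For a primitive $p^m$-th root of unity $s$, let
\[ \tau_s=\cO[s][X]/(X^n-s),\]
where $t$ acts as multiplication by $X$ and $\gamma$ as the substitution $X\mapsto X^q$. In an irreducible representation of $P$ on which $z$ is non-trivial, $t$ has at least $n$ distinct eigenvalues. Such a representation therefore has dimension $n$, its character vanishes off $Z$, and it is some $\tau_s\otimes\chi$ with $\chi$ a character of $B'$.

Fix $s$, let $\zeta$ be a primitive $p$-th root of unity, and put $F=u(\tau_s\otimes\cO[B'])\in\cO[s][B']^\times$. We shall prove that
\begin{equation}\label{eq:cong}
F\equiv1\pmod{n(\zeta-1)}.
\end{equation}
This completes the induction, for the following reason. By the description of the characters, $\cL_u$ is given on $P$ by an element $a$ of $(1-z)E[Z]$. The map $E[Z]\to E[s][B']$ given by $t^n\mapsto s$ sends $a$ to $n^{-1}\log F$. By \eqref{eq:cong} this image is divisible by $\zeta-1$, so $a\in(1-z)\cO[Z]$. Since $z^p=1$, we have $\cL_u(f\circ[p])=0$ for all class functions $f$ on $P$. Hence $\Gamma_u=\cL_u$ is integral on $P$.

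\subsection{The family of $q$-stable polynomials}

Consider the endomorphism of the space of monic polynomials of degree $n$ over $\cO[s]$ which raises all roots to the $q$-th power. Let $\cR$ be the completed local ring of its fixed-point scheme at the point $(X-1)^n$ of the special fibre. Rings of this kind occur in the study of Gelfand--Graev representations; see Helm \cite{helm}. The ring $\cR$ is cut out by $n$ equations in $n$ variables, and the fixed-point scheme has finitely many geometric points in characteristic $p$. So $\cR$ is a finite flat complete intersection over $\cO[s]$.

An $\overline E$-point of $\cR$ is a polynomial whose roots are $p$-power roots of unity, permuted by $\alpha\mapsto\alpha^q$. A root of order $p^{m+j}$ has an orbit of length $p^j$. Hence the polynomial is either $X^n-s'$, with $s'$ a primitive $p^m$-th root of unity, or has all its roots in $\mu_{p^{m+k-1}}$.

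Near such a point we may use as coordinates the sums $\sum_\beta\log(\beta/\alpha)^j$. Here $\alpha$ is a root, $j$ runs from $1$ to its multiplicity, and $\beta$ runs over the roots near $\alpha$. The endomorphism permutes these coordinates and multiplies them by $q^j$. So $1$ is not an eigenvalue of its differential, and $\cR$ is reduced. At $X^n-s$, the Jacobian of the fixed-point equations is $\pm(q^n-1)$, which has valuation $m+k$.

Let $h$ be the universal polynomial and $T=\cR[X]/(h)$. By the Cayley--Hamilton theorem, $h(X^q)=0$ in $T$. So we can let $t$ act by $X$ and $\gamma$ by $X\mapsto X^q$. Residually both are unipotent for the filtration by powers of $X-1$, so this defines a continuous action of $A_m$. Put
\[ \widetilde F=u(T\otimes\cO[B'])\in\cR[B'].\]
At $X^n-s$ it specializes to $F$. At a point with roots in $\mu_{p^{m+k-1}}$, the element $z$ acts unipotently. The semisimplification then factors through $\cG_{k-1}$, so $\widetilde F$ specializes to $1$.

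Let $c\in\cR$ be any coefficient of $\widetilde F-1$. Then $c\prod_{s'\ne s}(h(0)+s')$ vanishes at every point except possibly $X^n-s$. It therefore annihilates the kernel of the corresponding map $\cR\to\cO[s]$. For a finite flat complete intersection, the image of this annihilator is generated by the Jacobian, by a lemma of Tate \cite[Proposition 2.1]{dSRS}. Thus
\[ c(X^n-s)\prod_{s'\ne s}(s'-s)\equiv0\pmod{p^{m+k}}.\]
The product generates the different $p^m(\zeta-1)^{-1}\cO[s]$. Hence $c(X^n-s)$ is divisible by $p^k(\zeta-1)$, which proves \eqref{eq:cong}. \qed

\end{document}
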